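\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[mathscr]{eucal}

\newtheorem{innerquoted}{Theorem}
\newenvironment{quotedthm}[1]
  {\renewcommand\theinnerquoted{#1}\innerquoted}{\endinnerquoted}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\wh}{\widehat}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\vx}{\vec{\xi}}
\newcommand{\vp}{\vec{p}}

\title[On the multilinear ball multiplier]{On the unboundedness of the multilinear ball multiplier on Lebesgue and Hardy spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

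\subjclass[2020]{Primary 42B15, 42B08, 42B30, 47H60}
\keywords{Fourier multipliers, Multilinear operators, Ball multiplier, Hardy spaces, Spherical sums}

\begin{document}

\begin{abstract}
Let $m,n\ge 2$. We prove that the characteristic function of the unit ball of $(\R^n)^m$ is not an $m$-linear Fourier multiplier from $H^{p_1}\times\cdots\times H^{p_m}$ to $L^{p,\infty}$ for any exponents $0<p_1,\dots,p_m\le\infty$ with $1/p=1/p_1+\dots+1/p_m$. In particular, the bilinear ball multiplier is unbounded in the local $L^2$ range, the case left open by Diestel and Grafakos. The construction uses no Besicovitch set. It also produces two continuous functions on $\T^n$ whose bilinear spherical Fourier sums diverge almost everywhere.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $m\ge2$. A bounded measurable function $\sigma$ on $(\R^n)^m$ defines the $m$-linear Fourier multiplier operator
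\begin{equation*}
T_\sigma(f_1,\dots,f_m)(x):=\int_{(\R^n)^m}\sigma(\vx\,)\,\wh{f_1}(\xi_1)\cdots\wh{f_m}(\xi_m)\,e^{2\pi i x\cdot(\xi_1+\dots+\xi_m)}\,d\vx ,
\end{equation*}
where $\vx=(\xi_1,\dots,\xi_m)$ and $\wh f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. We let it act on the class $\mathscr S_0(\R^n)$ of Schwartz functions all of whose moments vanish. As usual, $H^p(\R^n)$ denotes the real Hardy space if $0<p\le1$, and $L^p(\R^n)$ if $1<p\le\infty$. Throughout the paper the exponents satisfy
\begin{equation}\label{holder}
0<p_1,\dots,p_m\le\infty,\qquad \frac1p=\frac1{p_1}+\dots+\frac1{p_m}.
\end{equation}

For symbols with some smoothness there is an extensive theory, which starts with Coifman and Meyer \cite{CM} and, for conditions of H\"ormander type, with Tomita \cite{Tom}. Let $\mathcal L^2_s[\sigma]$ be the supremum over $j\in\Z$ of the $L^2_s$ Sobolev norms of $\sigma(2^j\cdot)\wh\Psi$, where $\Psi$ is a Littlewood--Paley function on $(\R^n)^m$. The first part of the next theorem is from \cite{LHH}, and the second part is due to Lee and Park \cite{LP}.

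\begin{quotedthm}{A}[\cite{LHH,LP}]\label{thmA}
Suppose that $p<\infty$ and $\mathcal L_s^2[\sigma]<\infty$, where
$$s>\frac{mn}2\qquad\text{and}\qquad s>\sum_{j=1}^m\max\Big\{\frac n{p_j},\frac n2\Big\}-\frac n2 .$$
Then $T_\sigma$ is bounded from $H^{p_1}\times\cdots\times H^{p_m}$ to $L^p$. If moreover $p_1,\dots,p_m\le1$ and the moments of $T_\sigma(f_1,\dots,f_m)$ vanish up to order $n/p-n$, then $L^p$ can be replaced by $H^p$.
\end{quotedthm}

The symbols in Theorem \ref{thmA} are continuous away from the origin. The basic test of what survives without smoothness is the characteristic function of the ball
$$\BB:=\big\{\vx\in(\R^n)^m:\ |\xi_1|^2+\dots+|\xi_m|^2<1\big\}.$$
In the linear case Fefferman \cite{Fe} showed that the ball of $\R^n$, $n\ge2$, is an $L^p$ multiplier only for $p=2$. For bilinear operators the role of $p=2$ is usually played by the \emph{local $L^2$ range} $2\le p_1,p_2,p'\le\infty$, in whose interior Lacey and Thiele \cite{LT} first bounded the bilinear Hilbert transform. On the line, Grafakos and Li obtained a positive result for the disc in this range.

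\begin{quotedthm}{B}[\cite{GL}]\label{thmB}
Let $m=2$ and $n=1$. If $2\le p_1,p_2<\infty$ and $1<p\le2$, then $T_{\chi_\BB}$ is bounded from $L^{p_1}(\R)\times L^{p_2}(\R)$ to $L^p(\R)$.
\end{quotedthm}

In higher dimensions, Diestel and Grafakos adapted Fefferman's argument to the exponents outside this range.

\begin{quotedthm}{C}[\cite{DG}]\label{thmC}
Let $m=2$, $n\ge2$ and $1<p_1,p_2,p<\infty$. If one of $p_1,p_2,p'$ is less than $2$, then $T_{\chi_\BB}$ is not bounded from $L^{p_1}(\R^n)\times L^{p_2}(\R^n)$ to $L^p(\R^n)$.
\end{quotedthm}

Theorem \ref{thmC} was extended to more general domains by Grafakos and Reguera \cite{GR} and by Gautam \cite{Ga}, again outside the local $L^2$ range. The restriction comes from the method, since compressing tubes into a Besicovitch set gives a gain only when some exponent is below $2$. To our knowledge, the local $L^2$ range has remained open for $n\ge2$, apart from its corners, where one can use the unboundedness of the Hilbert transform on $L^1$ and $L^\infty$. Any failure there has to be delicate. Indeed, for every $\alpha>0$ the Bochner--Riesz symbol $(1-|\xi_1|^2-|\xi_2|^2)_+^\alpha$ is a bilinear multiplier when $p_1=p_2=2$ \cite{BGSY}, and also when $n=2$ and $2\le p_1,p_2\le4$ \cite{JLV}.

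In this paper we settle the question. The ball is a multiplier for no exponents at all, even if the inputs are taken in Hardy spaces and only a weak type bound is required. Let $\|\sigma\|_{\vp}\in[0,\infty]$ be the least constant $C$ such that
$$\|T_\sigma(f_1,\dots,f_m)\|_{L^{p,\infty}(\R^n)}\le C\prod_{j=1}^m\|f_j\|_{H^{p_j}(\R^n)}\qquad\text{for all } f_1,\dots,f_m\in\mathscr S_0(\R^n),$$
where $L^{\infty,\infty}:=L^\infty$. Our main result is the following.

\begin{theorem}\label{main}
Let $m\ge2$ and $n\ge2$. Then $\|\chi_\BB\|_{\vp}=\infty$ for all exponents satisfying \eqref{holder}.
\end{theorem}

Since $\|f\|_{L^q}\lesssim\|f\|_{H^q}$ on $\mathscr S_0$, this rules out all the corresponding estimates between Lebesgue spaces and all estimates into $H^p$.

The counterexample consists of bounded functions, and the output is large on most of the space. It therefore also gives divergence of Fourier series. For $f,g\in L^1(\T^n)$ consider the bilinear spherical sums
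$$S_R(f,g)(x):=\sum_{\substack{\xi,\eta\in\Z^n\\ |\xi|^2+|\eta|^2<R^2}}\wh f(\xi)\,\wh g(\eta)\,e^{2\pi ix\cdot(\xi+\eta)},$$
which converge to $fg$ when $f$ and $g$ are smooth.

\begin{theorem}\label{torus}
Let $n\ge2$.
\begin{enumerate}
\item For each $0<\epsilon<1$ there is $c>0$ with the following property. For every sufficiently large $R$ there are trigonometric polynomials $f,g$ with $\|f\|_\infty,\|g\|_\infty\le1$ and
$$\big|\{x\in\T^n:\ |S_R(f,g)(x)|\le c\log\log R\}\big|\le\epsilon .$$
\item If $\phi$ is positive and $\phi(R)=o(\log\log R)$ as $R\to\infty$, then there are $f,g\in C(\T^n)$ and radii $R_j\to\infty$ such that
$$\lim_{j\to\infty}\frac{|S_{R_j}(f,g)(x)|}{\phi(R_j)}=\infty\qquad\text{for almost every }x\in\T^n.$$
\end{enumerate}
\end{theorem}

Thus the bilinear spherical sums of two continuous functions need not even converge in measure. On $\R^n$ the same polynomials give a lower bound for every way of smoothing the ball.

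\begin{corollary}\label{smoothing}
Let $m=2$, $n\ge2$, and let $\delta>0$ be sufficiently small. If $\sigma$ agrees with $\chi_\BB$ outside the $\delta$-neighborhood of $\partial\BB$, then $\|\sigma\|_{\vp}\gtrsim\log\log(1/\delta)$, with a constant depending only on $n,p_1,p_2$.
\end{corollary}

Theorem \ref{main} is a special case of a local criterion, which involves only a sequence of normal vectors. We write $\nabla_j$ for the gradient in $\xi_j$.

\begin{theorem}\label{criterion}
Let $U\subset(\R^n)^m$ be open, let $\Phi\in C^1(U)$ be real-valued, and suppose that $\sigma=\chi_{\{\Phi<0\}}$ on $U$. Let
$$\Xi_\nu=(\xi_1,\eta_\nu,\xi_3,\dots,\xi_m)\in U,\qquad \nu=1,2,\dots,$$
be zeros of $\Phi$ that differ only in the second entry, and put $a_\nu:=\nabla_1\Phi(\Xi_\nu)$ and $b_\nu:=\nabla_2\Phi(\Xi_\nu)$. Assume that there are $\yy,\yy'\in\R^n$ such that
\begin{equation}\label{normals}
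\yy\cdot a_\nu\to1,\qquad \yy\cdot b_\nu\to1,\qquad \yy'\cdot a_\nu=0,\qquad 0\ne\yy'\cdot b_\nu\to0 .
\end{equation}
Then $\|\sigma\|_{\vp}=\infty$ for all exponents satisfying \eqref{holder}.
\end{theorem}

\begin{corollary}\label{domains}
Let $m=2$. In each of the following cases, $\|\chi_\Omega\|_{\vp}=\infty$ for all exponents satisfying \eqref{holder}.
\begin{enumerate}
\item $n\ge2$, and $\Omega=\{\Phi<0\}$ is bounded and nonempty, where $\Phi(\xi,\eta)=\Phi_1(\xi)+\Phi_2(\eta)$ is of class $C^1$ and $\nabla\Phi\ne0$ on $\partial\Omega$.
\item $n\ge2$ and $\Omega=\{(\xi,\eta):|\xi|<|\eta|\}$.
\item $n\ge3$, and $\Omega=\{\Phi<0\}$ near a zero of a $C^2$ function $\Phi$ at which the following holds: $\nabla_1\Phi$ and $\nabla_2\Phi$ are linearly independent, and for some $\yy'$ orthogonal to both, the vectors
$$\nabla_2\Phi,\qquad\nabla_2(\yy'\cdot\nabla_1\Phi),\qquad\nabla_2(\yy'\cdot\nabla_2\Phi)$$
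are linearly independent.
\end{enumerate}
\end{corollary}

The condition in (3) holds for an open dense set of values of the first and second derivatives of $\Phi$ at a single point. In this sense, a generic smooth domain is never a bilinear multiplier when $n\ge3$.

\begin{remark}
The proof of Theorem \ref{main} uses only a neighborhood of one boundary point, at which $\xi_1+\dots+\xi_m\ne0$. The conclusion therefore persists if $\chi_\BB$ is multiplied by a smooth cutoff that equals $1$ there and vanishes near $\{\xi_1+\dots+\xi_m=0\}$. So cancellation of the kind assumed in Theorem \ref{thmA} does not help.
\end{remark}

\begin{remark}
We do not decide the case $n=1$, $m\ge3$, and we do not know whether the rate $\log\log R$ is optimal. Some smooth domains, such as $\{|\xi|^2+|\eta|^2+|\xi+\eta|^2<1\}$, do not satisfy \eqref{normals}. The argument also says nothing about a single half-space, which corresponds to the two-dimensional bilinear Hilbert transforms studied in \cite{DT}.
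\end{remark}

We now describe the construction for $m=n=2$. Consider $N$ tangent half-spaces of $\BB$ with normals $(a,b_i)$, where $a=(1,0)$, $b_i=(\cos\theta_i,\sin\theta_i)$ and $\theta_1\ll\dots\ll\theta_N\ll1$. The $i$-th half-space gives rise to the operator
$$\mathrm{p.v.}\int_\R f(x+ta)\,g_i(x+tb_i)\,\frac{dt}t .$$
The first function is the same for all $i$. We take it to be a product of $N$ square waves whose wave vectors $\zeta_l\perp b_l$ lie on a hyperbola. On the scale of $t$ at which the $i$-th factor moves, three things happen.
\begin{itemize}
\item The factors with $l<i$ are almost constant in the direction $a$.
\item The factors with $l>i$ are moved in almost the same way by $a$ and by $b_i$. They cancel if we put a copy of them into $g_i$.
\item The $i$-th factor is constant in the direction $b_i$. Hence $g_i$ may be localized, at no cost, near the jumps of this factor.
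\end{itemize}
What remains is the Hilbert transform of one square wave, which has size $\log N$ on a set of density about $1/N$. The $N$ sets obtained in this way are independent, so together they fill most of the space. Since $g_i$ lives on the $i$-th set, the functions $g_i$ can be added up into one bounded function. The precise form of this heuristic is Lemma \ref{keylemma}.

Several ingredients are classical. Testing many tangent half-spaces at once by modulation is the idea of Meyer's lemma in \cite{Fe}, used bilinearly in \cite{DG,GR,Ga}. Treating widely separated frequencies as independent variables on a torus is as in Bourgain \cite{Bo}, and the passage from exponential sums to Schwartz functions follows de Leeuw \cite{dL}. Constructions with widely separated frequencies have given counterexamples for all exponents before, for bilinear Marcinkiewicz multipliers \cite{GK} and for maximal directional Hilbert transforms \cite{Ka}. The new point is the three-way separation described above.

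\subsection*{Notation}
We write $\T=\R/\Z$, $e(t):=e^{2\pi it}$ and $e_\xi(x):=e(x\cdot\xi)$. Tori carry their Haar probability measure. The standard basis of $\R^n$ is $\ee_1,\dots,\ee_n$, and $B(0,r)$ is the ball of radius $r$ in $\R^n$. The upper density of $A\subset\R^n$ is $\limsup_{r\to\infty}|A\cap B(0,r)|/|B(0,r)|$. For $k\in\Z^N$ we write $k\prec0$ if $k\neq0$ and the last nonzero coordinate of $k$ is negative. The symbol $X\lesssim Y$ stands for $X\le CY$ with an inessential constant $C$.

\section{Preliminaries}

By an \emph{exponential sum} we mean a function $h=\sum_{\xi\in\Lambda}c(\xi)e_\xi$ with a finite set $\Lambda\subset\R^n\setminus\{0\}$. An $m$-tuple of exponential sums $h_j=\sum_{\xi\in\Lambda_j}c_j(\xi)e_\xi$ is \emph{admissible for $\sigma$} if $\|h_j\|_\infty\le1$ for all $j$ and $\sigma$ is constant on a neighborhood of each point of $\Lambda_1\times\cdots\times\Lambda_m$. In that case we put
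$$T_\sigma(h_1,\dots,h_m):=\sum_{\vx\in\Lambda_1\times\cdots\times\Lambda_m}\sigma(\vx\,)\,c_1(\xi_1)\cdots c_m(\xi_m)\,e_{\xi_1+\dots+\xi_m}.$$

The first lemma transfers lower bounds from exponential sums to Hardy spaces. It uses the Littlewood--Paley characterization \cite[\S2.2]{Gr}
\begin{equation}\label{LPchar}
\|f\|_{H^q}\sim\|\mathfrak g f\|_{L^q},\qquad \mathfrak g f:=\Big(\sum_{j\in\Z}|\psi_j*f|^2\Big)^{1/2},\qquad 0<q\le1,\quad f\in\mathscr S_0,
\end{equation}
where $\{\wh{\psi_j}\}$ is a smooth dyadic partition of unity on $\R^n\setminus\{0\}$.

\begin{lemma}\label{transfer}
Let $(h_1,\dots,h_m)$ be admissible for $\sigma$, and suppose that the set $\{|T_\sigma(h_1,\dots,h_m)|>\lambda\}$ has upper density at least $1/2$. Then $\|\sigma\|_{\vp}\ge c\lambda$, where $c>0$ depends only on $n,m,p_1,\dots,p_m$.
\end{lemma}

\begin{proof}
Fix a Schwartz function $\varphi$ such that $\wh\varphi$ has compact support and $|\varphi|\ge1$ on $B(0,1)$. Put $\varphi_r:=\varphi(\cdot/r)$. For large $r$ the functions $h_j\varphi_r$ belong to $\mathscr S_0$, and admissibility gives
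$$T_\sigma(h_1\varphi_r,\dots,h_m\varphi_r)=\varphi_r^m\,T_\sigma(h_1,\dots,h_m).$$
Along a sequence $r\to\infty$, the $L^{p,\infty}$ norm of this function is therefore at least a constant times $\lambda r^{n/p}$. By \eqref{holder}, it suffices to show that
\begin{equation}\label{hardybound}
\limsup_{r\to\infty}\,r^{-n/q}\|h\varphi_r\|_{H^q}\le C_{n,q}
\end{equation}
for $0<q\le\infty$ and every exponential sum $h=\sum c(\xi)e_\xi$ with $\|h\|_\infty\le1$.

This is obvious for $q>1$, so let $q\le1$ and fix $M>n/q$. For large $r$, only a fixed finite set of indices $j$ contributes to $\mathfrak g(h\varphi_r)$. For each of them,
\begin{align*}
\big|\psi_j*(h\varphi_r)(x)-\varphi_r(x)\,\psi_j*h(x)\big|&\le\int|\psi_j(y)|\,|\varphi_r(x-y)-\varphi_r(x)|\,dy\\
&\le C_{j}\,r^{-1}(1+|x|/r)^{-M}.
\end{align*}
Together with $(\mathfrak gh)^q\le1+(\mathfrak gh)^2$, this yields
$$r^{-n}\|\mathfrak g(h\varphi_r)\|_{L^q}^q\le r^{-n}\int|\varphi_r|^q\big(1+(\mathfrak gh)^2\big)\,dx+C_h\,r^{-q}.$$
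The function $(\mathfrak gh)^2$ is a finite sum of exponentials, and its constant term is
$$\sum_j\sum_\xi|\wh{\psi_j}(\xi)c(\xi)|^2\lesssim\sum_\xi|c(\xi)|^2\le\|h\|_\infty^2\le1 .$$
The contribution of the other terms tends to zero by the Riemann--Lebesgue lemma. Now \eqref{hardybound} follows from \eqref{LPchar}.
\end{proof}

The second lemma will prevent cancellation between different half-spaces.

\begin{lemma}\label{phases}
Let $c_1,\dots,c_N\in\mathbb C$ and $0<\lambda<A\le\max_i|c_i|$. Then
$$\Big|\Big\{\omega\in\T^N:\ \Big|\sum_{i=1}^Ne(\omega_i)c_i\Big|\le\lambda\Big\}\Big|\le\frac\lambda A .$$
\end{lemma}

\begin{proof}
Choose $i$ with $|c_i|\ge A$ and fix all $\omega_l$ with $l\ne i$. As $\omega_i$ varies, the sum runs over a circle of radius $|c_i|$. This circle meets a disc of radius $\lambda$ in an arc whose angle is at most $2\arcsin(\lambda/|c_i|)\le\pi\lambda/A$.
\end{proof}

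The third lemma realizes the order $\prec$ by a linear form.

\begin{lemma}\label{lex}
Let $D\ge1$ and $Q\ge8D$. Let $k\in\Z^N\setminus\{0\}$ satisfy $|k_l|\le2D$ for all $l$, and let $k_{l_0}$ be its last nonzero coordinate. Then $|\sum_lk_lQ^l|\ge Q^{l_0}/2$, and $\sum_lk_lQ^l<0$ if and only if $k\prec0$.
\end{lemma}

\begin{proof}
We have $|\sum_{l<l_0}k_lQ^l|\le4DQ^{l_0-1}\le Q^{l_0}/2$.
\end{proof}

\section{Proof of Theorem \ref{main} : Reduction}

We first derive Theorem \ref{main} and Corollary \ref{domains} from Theorem \ref{criterion}. Put
$$v_\nu:=\cos(1/\nu)\,\ee_1+\sin(1/\nu)\,\ee_2 .$$

For the ball, take $\Phi=\frac{\sqrt m}2(|\vx\,|^2-1)$, $\xi_j=\ee_1/\sqrt m$ for $j\ne2$, and $\eta_\nu=v_\nu/\sqrt m$. Then $\Phi(\Xi_\nu)=0$, $a_\nu=\ee_1$ and $b_\nu=v_\nu$. So \eqref{normals} holds with $\yy=\ee_1$ and $\yy'=\ee_2$, and Theorem \ref{main} follows. The same normals occur in Corollary \ref{domains} (2), with $\Phi=|\xi|-|\eta|$ and $\Xi_\nu=(\ee_1,-v_\nu)$.

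In case (1), among the points of $\overline\Omega$ at which $\ee_1\cdot(\xi+\eta)$ is maximal, choose a point $(\xi^0,\eta^0)$ with $|\eta^0|$ maximal. It lies on $\partial\Omega$, and $\nabla\Phi_1(\xi^0)=\nabla\Phi_2(\eta^0)=\gamma\ee_1$ for some $\gamma\ne0$. Near $\eta^0$, the set $\Sigma:=\{\eta:\Phi(\xi^0,\eta)=0\}$ is a $C^1$ hypersurface, and $\{\xi^0\}\times\Sigma\subset\overline\Omega$ there. Suppose that $\nabla\Phi_2$ were parallel to $\ee_1$ on a neighborhood of $\eta^0$ in $\Sigma$. Then $\Sigma$ would contain a neighborhood of $\eta^0$ in the hyperplane $\eta^0+\ee_1^\perp$, contradicting the maximality of $|\eta^0|$. Hence there are $q\in\{2,\dots,n\}$ and points $\eta_\nu\to\eta^0$ of $\Sigma$ with $\ee_q\cdot\nabla\Phi_2(\eta_\nu)\ne0$. Now \eqref{normals} holds for $\Xi_\nu=(\xi^0,\eta_\nu)$, $\yy=\ee_1/\gamma$ and $\yy'=\ee_q$.

In case (3), let $(\xi^0,\eta^0)$ be the given point. The $C^1$ map
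$$\eta\mapsto\big(\Phi,\ \yy'\cdot\nabla_1\Phi,\ \yy'\cdot\nabla_2\Phi\big)(\xi^0,\eta)\in\R^3$$
vanishes at $\eta^0$ and is a submersion there. So for large $\nu$ it takes the value $(0,0,1/\nu)$ at some $\eta_\nu$, with $\eta_\nu\to\eta^0$. Choosing $\yy$ with $\yy\cdot\nabla_1\Phi=\yy\cdot\nabla_2\Phi=1$ at $(\xi^0,\eta^0)$, we obtain \eqref{normals}.

By Lemma \ref{transfer}, Theorem \ref{criterion} is in turn a consequence of the following statement, in which no exponents appear.

\begin{proposition}\label{mainprop}
Under the hypotheses of Theorem \ref{criterion}, for every $\lambda>0$ there is a tuple $(h_1,\dots,h_m)$, admissible for $\sigma$, such that $\{|T_\sigma(h_1,\dots,h_m)|>\lambda\}$ has upper density at least $1/2$.
\end{proposition}

We prove it in the next section.

\section{Proof of Theorem \ref{main} : Proof of Proposition \ref{mainprop}}

For $1\le i\le N$ and $k,k'\in\Z^N$ we define
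$$k\oplus_ik':=\big(k_1,\dots,k_i,\ k_{i+1}+k'_{i+1},\dots,k_N+k'_N\big).$$
Note that the coordinate $k'_i$ does not appear. The proposition rests on the following lemma about the torus $\T^N$.

\begin{lemma}\label{keylemma}
For each $0<\epsilon<1$ there is $c>0$ such that, for every sufficiently large $N$, there are trigonometric polynomials $F,G_1,\dots,G_N$ on $\T^N$ with the following properties, where $D:=8N^4$.
\begin{enumerate}
\item $|F|\le1$ and $\sum_{i=1}^N|G_i|\le1$.
\item If $\wh F(k)\ne0$, then $1\le|k_l|\le D$ for all $l$. If $\wh{G_i}(k')\ne0$, then $k'_l=0$ for $l<i$ and $|k'_l|\le D$ for $l\ge i$.
\item The functions
\begin{equation}\label{Pidef}
\Pi_i(z):=\sum_{k\oplus_ik'\prec0}\wh F(k)\,\wh{G_i}(k')\,e\big((k+k')\cdot z\big)
\end{equation}
satisfy $\max_i|\Pi_i(z)|>c\log N$ outside a set of measure at most $\epsilon$.
\end{enumerate}
\end{lemma}

Its proof is postponed to Section \ref{keysection}. We call $(i,k,k')$ \emph{active} if $\wh F(k)\wh{G_i}(k')\ne0$. For an active triple we have $k_i\ne0$, so the last nonzero coordinate of $k\oplus_ik'$ has index at least $i$. Lemma \ref{lex} then shows that, for $Q\ge8D$, the number
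$$\ell_i(k,k'):=\sum_{l=1}^Nk_lQ^l+\sum_{l>i}k'_lQ^l$$
satisfies
\begin{equation}\label{ell}
|\ell_i(k,k')|\ge Q^i/2,\qquad\text{and}\qquad \ell_i(k,k')<0\iff k\oplus_ik'\prec0 .
\end{equation}

Given $\lambda$, we apply Lemma \ref{keylemma} with $\epsilon=1/4$ and with $N$ so large that $c\log N\ge3\lambda$. Put $Q:=8D$ and $\rho:=(3NDQ^N)^{-1}$.

\subsection{Choice of the frequencies}
Write $\beta_\nu:=\yy'\cdot b_\nu$. By \eqref{normals} we can select $N$ of the points $\Xi_\nu$ and relabel them $\Xi_1,\dots,\Xi_N$, choosing $\Xi_N$ first and $\Xi_1$ last, so that
$$|\yy\cdot a_i-1|\le\rho,\qquad|\yy\cdot b_i-1|\le\rho,\qquad|\beta_i|\le\rho|\beta_l|\quad\text{for }i<l .$$
Define the wave vectors
$$\zeta_l:=Q^l\Big(\yy-\frac{\yy'}{\beta_l}\Big),\qquad l=1,\dots,N .$$
Since $\yy'\cdot a_i=0$, we have $a_i\cdot\zeta_l=Q^l\,\yy\cdot a_i$ and $b_i\cdot\zeta_l=Q^l(\yy\cdot b_i-\beta_i/\beta_l)$. Therefore
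\begin{equation}\label{three}
\begin{aligned}
|a_i\cdot\zeta_l-Q^l|&\le\rho Q^N&&\text{for all }l,\\
|b_i\cdot\zeta_i|&\le\rho Q^N,&&\\
|b_i\cdot\zeta_l-Q^l|&\le2\rho Q^N&&\text{for }l>i .
\end{aligned}
\end{equation}
For $k\in\Z^N$ let $\zeta(k):=\sum_lk_l\zeta_l$, and put
$$L_i(k,k'):=a_i\cdot\zeta(k)+b_i\cdot\zeta(k').$$
If $(i,k,k')$ is active, then $k'_l=0$ for $l<i$, so \eqref{three} gives
$$|L_i(k,k')-\ell_i(k,k')|\le3\rho NDQ^N=1 .$$
By \eqref{ell}, $L_i(k,k')$ is nonzero and has the sign of $\ell_i(k,k')$. These are finitely many strict inequalities. After a small perturbation of $\zeta_1,\dots,\zeta_N$ we may therefore also assume that $\zeta(k)\ne0$ for all $k\in\Z^N\setminus\{0\}$.

Since $\Phi(\Xi_i)=0$ and $\Phi\in C^1$, as $t\to0^+$ we have
$$\Phi\big(\xi_1+t\zeta(k),\ \eta_i+t\zeta(k'),\ \xi_3,\dots,\xi_m\big)=tL_i(k,k')+o(t).$$
Fix $t>0$ so small that, for every active triple, the point on the left lies in $U$ and the value of $\Phi$ there has the sign of $\ell_i(k,k')$. This property is stable under small changes of $\xi_1,\eta_1,\dots,\eta_N,\xi_3,\dots,\xi_m$, and we make such a change so that no entry of any of these points is zero. We conclude that, for every active triple,
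\begin{equation}\label{signs}
\text{near }\big(\xi_1+t\zeta(k),\eta_i+t\zeta(k'),\xi_3,\dots,\xi_m\big),\qquad
\sigma\equiv\begin{cases}1&\text{if }k\oplus_ik'\prec0,\\0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Choice of the functions}
Let $z(x):=(t\zeta_1\cdot x,\dots,t\zeta_N\cdot x)\in\T^N$. For $\omega\in\T^N$ set
$$h_1:=e_{\xi_1}\,(F\circ z),\qquad h_2^\omega:=\sum_{i=1}^Ne(\omega_i)\,e_{\eta_i}\,(G_i\circ z),\qquad h_j:=e_{\xi_j}\quad(j\ge3).$$
This tuple is admissible by Lemma \ref{keylemma} (1) and \eqref{signs}. Comparing \eqref{signs} with \eqref{Pidef}, we find
\begin{equation}\label{output}
\big|T_\sigma(h_1,h_2^\omega,h_3,\dots,h_m)(x)\big|=\Big|\sum_{i=1}^Ne(\omega_i)\,e_{\eta_i}(x)\,\Pi_i(z(x))\Big| .
\end{equation}

For $k\ne0$, the averages of $e(k\cdot z(x))=e_{t\zeta(k)}(x)$ over $B(0,r)$ tend to zero as $r\to\infty$. By Weyl's criterion, the distribution of $z(x)$ for $x\in B(0,r)$ converges weakly to Haar measure. The set $O:=\{z:\max_i|\Pi_i(z)|>c\log N\}$ is open and has measure at least $3/4$, so
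$$\liminf_{r\to\infty}\frac{|\{x\in B(0,r):z(x)\in O\}|}{|B(0,r)|}\ge\frac34 .$$
If $z(x)\in O$, then Lemma \ref{phases} shows that \eqref{output} exceeds $\lambda$ for a set of $\omega$ of measure at least $2/3$.

Let $d_r(\omega)$ be the proportion of $B(0,r)$ on which \eqref{output} exceeds $\lambda$. By Fubini's theorem and Fatou's lemma applied to $1-d_r$, with $r$ running through the integers,
$$\int_{\T^N}\limsup_{r\to\infty}d_r(\omega)\,d\omega\ge\limsup_{r\to\infty}\int_{\T^N}d_r(\omega)\,d\omega\ge\frac34\cdot\frac23=\frac12 .$$
Hence $\limsup_rd_r(\omega)\ge1/2$ for some $\omega$, and Proposition \ref{mainprop} is proved.

\section{Proof of Lemma \ref{keylemma}}\label{keysection}

Fix $K\ge1$ with $e^{-K}\le\epsilon/3$, and put $M:=(3K/\epsilon)^{1/2}$. Throughout this section $N$ is large in terms of $\epsilon$. For $v\in L^2(\T)$ let $P_-v(t):=\sum_{k<0}\wh v(k)e(kt)$.

\subsection{The construction}
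On $\T$ consider the functions
$$u_0(t):=\operatorname{sgn}\sin2\pi t,\qquad w_0:=\chi_E,\qquad\text{where }E:=(0,K/N).$$
We have $\wh{u_0}(k)=2/(\pi\mathrm{i}k)$ for odd $k$ and $\wh{u_0}(k)=0$ for even $k$. Thus, almost everywhere,
$$\operatorname{Im}P_-u_0(t)=\frac2\pi\sum_{j\ge1\text{ odd}}\frac{\cos2\pi jt}j=\frac1\pi\log|\cot\pi t| .$$
Since $\cot(\pi K/N)\ge N^{1/2}$, it follows that
\begin{equation}\label{large}
|P_-u_0|\ge\frac1{2\pi}\log N\qquad\text{almost everywhere on }E .
\end{equation}

Let $u$ and $w$ be the Fej\'er means of $u_0$ and $w_0$ of degree $d:=4N^4$. Then
$$-1\le u\le1,\qquad\int_\T u=0,\qquad0\le w\le1,\qquad\int_\T w=\frac KN .$$
The Fourier coefficients of $u_0$ and $w_0$ at $k\neq0$ are at most $1/|k|$ in modulus, and
$$2\sum_{k=1}^d\frac1{(d+1)^2}+2\sum_{k>d}\frac1{k^2}\le\frac4d=N^{-4}.$$
By Parseval's identity,
\begin{equation}\label{approx}
\|u-u_0\|_2,\ \ \|w-w_0\|_2,\ \ \|P_-u-P_-u_0\|_2\ \le\ N^{-2}.
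\end{equation}

We now define
$$F(z):=\prod_{l=1}^Nu(z_l),\qquad G_i(z):=w(z_i)\prod_{l>i}\big(1-w(z_l)\big)u(z_l).$$
Property (2) holds because $u$ has mean zero and $D=2d$. Property (1) holds because
$$\sum_{i=1}^N|G_i(z)|\le\sum_{i=1}^Nw(z_i)\prod_{l>i}\big(1-w(z_l)\big)=1-\prod_{l=1}^N\big(1-w(z_l)\big)\le1 .$$

\subsection{A formula for $\Pi_i$}
Put
$$v:=(1-w)u^2,\qquad\mu:=\int_\T v,\qquad V_i(z):=\prod_{l>i}v(z_l),\qquad W_i(z):=\sum_{j\prec0}\wh{V_i}(j)e(j\cdot z).$$
The function $W_i$ depends only on $z_{i+1},\dots,z_N$. As $0\le V_i\le1$, we have
\begin{equation}\label{Wbound}
\|W_i\|_{L^2(\T^N)}\le1 .
\end{equation}
We claim that
\begin{equation}\label{formula}
\Pi_i(z)=\Big(\prod_{l<i}u(z_l)\Big)\,w(z_i)\,\Big(\mu^{N-i}P_-u(z_i)+u(z_i)W_i(z)\Big).
\end{equation}

To see this, let $(i,k,k')$ be active and put $j:=(0,\dots,0,k_{i+1}+k'_{i+1},\dots,k_N+k'_N)$. Since $k_i\ne0$, the condition $k\oplus_ik'\prec0$ means that
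$$\text{either}\quad j\prec0,\qquad\text{or}\quad j=0\ \text{ and }\ k_i<0 .$$
It does not involve $k_1,\dots,k_{i-1}$ or $k'_i$. Summing over these indices in \eqref{Pidef} gives the factor $w(z_i)\prod_{l<i}u(z_l)$. Summing over $k_l,k'_l$ for $l>i$, with $j$ fixed, gives $\wh{V_i}(j)e(j\cdot z)$, because $v$ is the product of $u$ and $(1-w)u$. The first alternative thus contributes $u(z_i)W_i(z)$, and the second contributes $\wh{V_i}(0)P_-u(z_i)=\mu^{N-i}P_-u(z_i)$. This proves \eqref{formula}.

By \eqref{approx} and $|u_0|=1$,
$$1\ge\mu\ge\int_\T u^2-\int_\T w\ge(1-N^{-2})^2-\frac KN\ge1-\frac{K+1}N .$$
Since $1-x\ge e^{-2x}$ for $0\le x\le1/2$, we get
\begin{equation}\label{mu}
\mu^{N-i}\ge e^{-2K-2}\qquad\text{for all }i .
\end{equation}

\subsection{The lower bound}
Let
$$X:=\big\{t\in\T:\ |u-u_0|+|w-w_0|+|P_-u-P_-u_0|>1/N\big\}.$$
By \eqref{approx} and Chebyshev's inequality, $|X|\le9N^{-2}$. We add to $X$ the null set on which $|u_0|\ne1$ or \eqref{large} fails. Consider the following subsets of $\T^N$:
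\begin{align*}
Z_1&:=\{z:\ z_i\notin E\text{ for all }i\},\\
Z_2&:=\{z:\ z_l\in X\text{ for some }l\},\\
Z_3&:=\{z:\ z_i\in E\text{ and }|W_i(z)|>M\text{ for some }i\}.
\end{align*}
We have $|Z_1|=(1-K/N)^N\le e^{-K}\le\epsilon/3$ and $|Z_2|\le9/N\le\epsilon/3$. Since $W_i$ does not depend on $z_i$, \eqref{Wbound} gives
$$|Z_3|\le N\cdot\frac KN\cdot\frac1{M^2}=\frac\epsilon3 .$$

Let $z\notin Z_1\cup Z_2\cup Z_3$, and choose $i$ with $z_i\in E$. Then
$$\prod_{l<i}|u(z_l)|\ge\Big(1-\frac1N\Big)^N\ge\frac14,\qquad w(z_i)\ge\frac12,\qquad|u(z_i)W_i(z)|\le M,$$
and $|P_-u(z_i)|\ge\frac1{2\pi}\log N-1$ by \eqref{large}. It follows from \eqref{formula} and \eqref{mu} that
$$|\Pi_i(z)|\ge\frac18\Big(e^{-2K-2}\Big(\frac{\log N}{2\pi}-1\Big)-M\Big)>\frac{e^{-2K-2}}{60}\log N$$
for large $N$. This is property (3), and Lemma \ref{keylemma} is proved.

\section{Proof of Theorem \ref{torus}}

We may assume that $n=2$, since we can use functions of the first two coordinates. The first assertion is contained in the following proposition.

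\begin{proposition}\label{lattice}
For each $0<\epsilon<1$ there is $c'>0$ such that, for every sufficiently large $R$, there are trigonometric polynomials $f,g$ on $\T^2$ with $\|f\|_\infty,\|g\|_\infty\le1$ and the following properties.
\begin{enumerate}
\item If $\wh f(\xi)\wh g(\eta)\ne0$, then $0.6R\le|\xi|,|\eta|\le0.8R$ and $\big||\xi|^2+|\eta|^2-R^2\big|\ge6R$.
\item $|S_R(f,g)|>c'\log\log R$ outside a set of measure at most $\epsilon$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{lattice}}
Let $N$ be the largest integer with $2^{10N^3}\le R$, and put $Q:=2^{N^2}$. For large $R$ we have
$$\log N\ge\tfrac14\log\log R,\qquad R\ge Q^{10N},\qquad Q\ge20ND .$$
Take $c,F,G_i,\Pi_i$ from Lemma \ref{keylemma}, applied with $\epsilon/2$. With $r:=R/\sqrt2$ and $s_i:=Q^{2i-4N}$, define
$$\xi^*:=(r,0),\qquad\eta_i^*:=r\Big(\sqrt{1-s_i^2},\,s_i\Big),\qquad\zeta_l:=\big(Q^l,-Q^{4N-l}\big)\in\Z^2 .$$
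Then $|\xi^*|^2+|\eta_i^*|^2=R^2$. Let $\xi^0$ and $\eta_i^0$ be lattice points within distance $1$ of $\xi^*$ and $\eta_i^*$. With $z(x):=(\zeta_1\cdot x,\dots,\zeta_N\cdot x)$ and $\omega\in\T^N$, set
$$f:=e_{\xi^0}\,(F\circ z),\qquad g^\omega:=\sum_{i=1}^Ne(\omega_i)\,e_{\eta_i^0}\,(G_i\circ z).$$
These are trigonometric polynomials bounded by $1$.

An active triple $(i,k,k')$ gives the frequencies
$$\xi=\xi^0+\sum_lk_l\zeta_l,\qquad\eta=\eta_i^0+\sum_{l\ge i}k'_l\zeta_l .$$
Both $|\xi-\xi^*|$ and $|\eta-\eta_i^*|$ are at most $1+2NDQ^{4N}\le Q^{4N+1}\le\sqrt{r/2}$. In particular $0.6R\le|\xi|,|\eta|\le0.8R$. We expand
$$\frac{|\xi|^2+|\eta|^2-R^2}{2r}=\frac{\xi^*\cdot(\xi-\xi^*)+\eta_i^*\cdot(\eta-\eta_i^*)}r+\frac{|\xi-\xi^*|^2+|\eta-\eta_i^*|^2}{2r}.$$
The last term is at most $1/2$, and the rounding to lattice points contributes at most $2$ to the first. Moreover,
$$\frac{\xi^*\cdot\zeta_l}r=Q^l,\qquad\frac{\eta_i^*\cdot\zeta_l}r=\sqrt{1-s_i^2}\;Q^l-Q^{2i-l}.$$
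Replacing $\sqrt{1-s_i^2}$ by $1$ changes the sum over $l$ by at most $NDQ^{N}s_i^2\le NDQ^{-3N}\le1/2$. After this replacement the coefficient of $k'_i$ vanishes, and $\sum_{l>i}|k'_l|Q^{2i-l}\le2DQ^{i-1}$. Hence
$$\Big|\frac{|\xi|^2+|\eta|^2-R^2}{2r}-\ell_i(k,k')\Big|\le3+2DQ^{i-1}\le\frac{Q^i}4 .$$
By \eqref{ell}, the number $|\xi|^2+|\eta|^2-R^2$ has modulus at least $rQ/2\ge6R$, and it is negative if and only if $k\oplus_ik'\prec0$. This proves (1), and it shows that
\begin{equation}\label{outputtorus}
|S_R(f,g^\omega)(x)|=\Big|\sum_{i=1}^Ne(\omega_i)\,e_{\eta_i^0}(x)\,\Pi_i(z(x))\Big| .
\end{equation}

Next we compare the distribution of $z(x)$ with Haar measure. Write $x_1=\sum_{j\ge1}d_jQ^{-j}$ in base $Q$. For $\tau\in[0,1)^N$ define
$$z'_l(x,\tau):=\frac{d_{l+1}+\tau_l}Q-Q^{4N-l}x_2\pmod1 .$$
The digits of $x_1$ are independent and uniformly distributed. Hence $z'(x,\tau)$ is uniformly distributed on $\T^N$ when $(x,\tau)$ is uniformly distributed. Also, $z'_l(x,\tau)$ and $z_l(x)$ are at distance at most $1/Q$ in $\T$.

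Each $\Pi_i$ is a sum of at most $(2D+1)^{2N}$ exponentials, with coefficients of modulus at most $1$ and frequencies in $[-2D,2D]^N$. Therefore, for large $N$,
$$|\Pi_i(z(x))-\Pi_i(z'(x,\tau))|\le4\pi ND\,(2D+1)^{2N}\,2^{-N^2}\le1 .$$
Lemma \ref{keylemma} (3) now implies that
$$\max_i|\Pi_i(z(x))|>c\log N-1\ge\frac c2\log N$$
for $x$ outside a set of measure at most $\epsilon/2$. For each such $x$, Lemma \ref{phases} shows that \eqref{outputtorus} exceeds $\frac{\epsilon c}4\log N$, except for a set of $\omega$ of measure at most $\epsilon/2$. By Fubini's theorem there is an $\omega$ for which (2) holds with $g=g^\omega$ and $c'=\epsilon c/16$.

\subsection{The second assertion}
We may assume that $\phi\ge1$. Let $c'_j$ be the constant in Proposition \ref{lattice} for $\epsilon=2^{-j}$. Choose radii $R_j$, large enough for the proposition to apply, such that
$$R_{j+1}\ge4R_j\qquad\text{and}\qquad c'_j\log\log R_j\ge8^j\phi(R_j).$$
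Let $f_j,g_j$ be the corresponding polynomials. The functions
$$f:=\sum_{j\ge1}2^{-j}f_j,\qquad g:=\sum_{j\ge1}2^{-j}g_j$$
are continuous.

Consider a frequency $\xi$ of $f_i$ and a frequency $\eta$ of $g_{i'}$, and use property (1). If $\max\{i,i'\}>j$, then $|\xi|^2+|\eta|^2>R_j^2$. If $i,i'\le j$ and $(i,i')\ne(j,j)$, then $|\xi|^2+|\eta|^2\le(0.64+0.04)R_j^2<R_j^2$. Hence
$$S_{R_j}(f,g)=4^{-j}S_{R_j}(f_j,g_j)+\sum_{\substack{i,i'\le j\\(i,i')\ne(j,j)}}2^{-i-i'}f_i\,g_{i'} .$$
The last sum is bounded by $1$. So $|S_{R_j}(f,g)|\ge2^j\phi(R_j)-1$ outside a set of measure at most $2^{-j}$, and the Borel--Cantelli lemma finishes the proof of Theorem \ref{torus}.

\subsection{Proof of Corollary \ref{smoothing}}
Apply Proposition \ref{lattice} with $\epsilon=1/2$ and $R=1/\delta$. For $x\in\R^n$ put
$$h_1(x):=f(\delta x_1,\delta x_2),\qquad h_2(x):=g(\delta x_1,\delta x_2).$$
By property (1), every pair of frequencies of $h_1$ and $h_2$ is at distance at least $2\delta$ from $\partial\BB$. Thus $(h_1,h_2)$ is admissible for $\sigma$, and
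$$T_\sigma(h_1,h_2)(x)=S_R(f,g)(\delta x_1,\delta x_2).$$
By property (2), the modulus of this periodic function exceeds $c'\log\log(1/\delta)$ on a set of density at least $1/2$. The corollary follows from Lemma \ref{transfer}.

\begin{thebibliography}{99}

\bibitem{BGSY} F. Bernicot, L. Grafakos, L. Song, and L. Yan, \emph{The bilinear Bochner--Riesz problem}, J. Anal. Math. \textbf{127} (2015), 179--217.

\bibitem{Bo} J. Bourgain, \emph{Some remarks on Banach spaces in which martingale difference sequences are unconditional}, Ark. Mat. \textbf{21} (1983), 163--168.

\bibitem{CM} R. R. Coifman and Y. Meyer, \emph{Au del\`a des op\'erateurs pseudo-diff\'erentiels}, Ast\'erisque \textbf{57} (1978).

\bibitem{dL} K. de Leeuw, \emph{On $L_p$ multipliers}, Ann. of Math. (2) \textbf{81} (1965), 364--379.

\bibitem{DT} C. Demeter and C. Thiele, \emph{On the two-dimensional bilinear Hilbert transform}, Amer. J. Math. \textbf{132} (2010), 201--256.

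\bibitem{DG} G. Diestel and L. Grafakos, \emph{Unboundedness of the ball bilinear multiplier operator}, Nagoya Math. J. \textbf{185} (2007), 151--159.

\bibitem{Fe} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. (2) \textbf{94} (1971), 330--336.

\bibitem{Ga} S. Z. Gautam, \emph{On curvature and the bilinear multiplier problem}, Rev. Mat. Iberoam. \textbf{28} (2012), 351--369.

\bibitem{Gr} L. Grafakos, \emph{Modern Fourier Analysis}, 3rd ed., Graduate Texts in Mathematics 250, Springer, New York, 2014.

\bibitem{GK} L. Grafakos and N. J. Kalton, \emph{The Marcinkiewicz multiplier condition for bilinear operators}, Studia Math. \textbf{146} (2001), 115--156.

\bibitem{GL} L. Grafakos and X. Li, \emph{The disc as a bilinear multiplier}, Amer. J. Math. \textbf{128} (2006), 91--119.

\bibitem{GR} L. Grafakos and M. C. Reguera Rodr\'iguez, \emph{The bilinear multiplier problem for strictly convex compact sets}, Forum Math. \textbf{22} (2010).

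\bibitem{JLV} E. Jeong, S. Lee, and A. Vargas, \emph{Improved bound for the bilinear Bochner--Riesz operator}, Math. Ann. \textbf{372} (2018), 581--609.

\bibitem{Ka} G. A. Karagulyan, \emph{On unboundedness of maximal operators for directional Hilbert transforms}, Proc. Amer. Math. Soc. \textbf{135} (2007), 3133--3141.

\bibitem{LT} M. Lacey and C. Thiele, \emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$}, Ann. of Math. (2) \textbf{146} (1997), 693--724.

\bibitem{LHH} J. Lee, Y. Heo, S. Hong, J. B. Lee, B. J. Park, Y. Park, and C. W. Yang, \emph{The H\"ormander multiplier theorem for $n$-linear operators}, Math. Ann. \textbf{381} (2021), 499--555.

\bibitem{LP} J. B. Lee and B. J. Park, \emph{On the boundedness of multilinear Fourier multipliers on Hardy spaces}, arXiv:2202.11901.

\bibitem{Tom} N. Tomita, \emph{A H\"ormander type multiplier theorem for multilinear operators}, J. Funct. Anal. \textbf{259} (2010), 2028--2044.

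\end{thebibliography}

\end{document}
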